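# Invariant measures for Hamiltonian flows and the global splitting of compact Kähler Poisson manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Kähler Poisson manifold is covered by the product of a symplectic manifold and a Poisson manifold whose bracket has a zero. We also prove that the bracket itself has a zero when $h^{2,0}=0$. This settles two conjectures of Druel, Pereira, Pym and Touzet. We deduce the non-emptiness part of Bondal's conjecture in all dimensions, and the full conjecture in dimension six.

## 1. Introduction

Throughout, $(X,\omega)$ is a connected compact Kähler manifold. Poisson structures and foliations are holomorphic. For a Poisson structure $\pi$, let $D_{2k}$ be the locus where its rank is at most $2k$.

### The problems and what was known

Let $2r$ be the minimal dimension of a symplectic leaf of $\pi$.

* **Global Weinstein splitting** [DPPT2, Conjecture 1.4]. There is a Poisson covering $M\times N\to X$ with $M$ symplectic of dimension $2r$. This was known in the presence of a simply connected compact leaf [DPPT1]. It was also known in corank at most one, and for projective $X$ with $r=1$ or $\dim X\le5$ (see [DPPT2]).
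* **Existence of zeros** [DPPT2, Conjecture 1.6]. One has $h^{2j,0}(X)\neq0$ for $0\le j\le r$. This was known for projective $X$ of dimension at most 6, for Fano sevenfolds, and for Fano eightfolds with $b_2=1$ [DPPT2].
* **Bondal's conjecture** [Bo]. If $X$ is Fano and $0\le 2k<\dim X$, then $D_{2k}$ is non-empty and has a component of dimension at least $2k+1$. This was known in dimension at most three [Po], four [GP] and, since June 2026, five [DPPT3]. These papers and [Az] give partial results in higher dimensions.

### New results

**Theorem 1.** Let $\pi$ be a Poisson structure on a compact Kähler manifold $X$, with minimal leaf dimension $2r$.

(a) There is a Poisson covering $M\times N\to X$, where $M$ is symplectic of dimension $2r$ and the Poisson structure of $N$ has a zero.

(b) $h^{2j,0}(X)\ne0$ for $0\le j\le r$.

(c) The closure of every leaf contains a leaf of dimension $2r$.

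**Theorem 2.** Let $F\subset T_X$ be a regular foliation with $c_1(F)=0$ in $H^2(X,\mathbb R)$. Then $T_X=F\oplus G$ for a foliation $G$, the bundle $\det F$ is torsion, and the universal cover of $X$ splits compatibly as a product.

The decomposition $T_X=F\oplus G$ was known when $K_X$ is pseudoeffective or a leaf is compact [LPT]. It was also known when $F$ is numerically flat, and in small rank or corank (see [DPPT2]).

**Theorem 3.** On a Fano manifold of any dimension, the closure of every symplectic leaf contains a zero of $\pi$. In particular, all $D_{2k}$ are non-empty. Bondal's conjecture holds in dimension six.

I do not prove Bondal's dimension bounds in dimension seven or more.

### Method and credits

A related question is studied by Gutierrez-Sagredo, Iglesias Ponte, Marrero and Padrón [GIMP]. They look for a volume preserved by Hamiltonian flows on the whole Poisson manifold, rather than leaf by leaf, and test the obstruction, the modular vector field, at a zero of the bracket. Here we allow the invariant volume to be a singular measure. We construct one in the closure of every leaf (§§2–3), and Hodge theory then forces it onto leaves of minimal dimension. The modular vector field at a zero gives the last step for sixfolds (§6).

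The use of a Monge–Ampère equation together with volume comparison comes from [DPS]. Closed currents as limits of pieces of leaves go back to Plante and Sullivan. The passage from such a current to a holomorphic form, and then to a splitting of $T_X$, follows [LPT, DPPT1, DPPT2].

Proposition 6 is the case of two integrable summands in Beauville's splitting conjecture [Be]; see [BPT] for a summand of rank one. I have an unverified recollection that a proof, also by analytic continuation and area estimates, was announced in 2026. I give a complete proof and claim no priority for that proposition.

## 2. Almost invariant densities

A Kähler manifold has *bounded geometry* if every point is the centre of a holomorphic chart onto the unit ball in which the metric is uniformly equivalent to the Euclidean one, with uniform bounds on derivatives of each order. Write $C_b^\infty$ for the functions that are uniformly bounded in these charts, together with their derivatives of each order.

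We use the following theorem of Cheng and Yau [CY, Theorem 4.4]. Let $(M,\omega)$ be complete, of bounded geometry and of dimension $p$. For $f\in C_b^\infty$ and $\varepsilon>0$ there is $u\in C_b^\infty$ such that $\omega'=\omega+i\partial\bar\partial u$ is uniformly equivalent to $\omega$ and
$$\omega'^p=e^{\varepsilon u+f}\omega^p .$$

We normalise by $\Delta u=g^{j\bar k}u_{j\bar k}$ and $|\nabla u|^2=g^{j\bar k}u_ju_{\bar k}$. Norms and integrals refer to $\omega$ and $\omega^p$.

**Proposition 4.** Let $(M,\omega)$ be connected, complete and of bounded geometry. Suppose $\operatorname{Ric}\omega=i\partial\bar\partial f$ with $f\in C_b^\infty$. Then for every $\delta>0$ there is a Lipschitz function $\chi>0$ with
$$\int_M\chi=1,\qquad \int_M|\nabla\chi|\le4\sqrt p\,\delta .$$

*Proof.* Take $u$ and $\omega'$ as above. Then
$$\operatorname{Ric}\omega'=-\varepsilon\, i\partial\bar\partial u=-\varepsilon\omega'+\varepsilon\omega\ \ge\ -\varepsilon\omega' .$$
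Let $\rho$ be the $\omega'$-distance from a point, scaled by a universal constant so that $i\partial\rho\wedge\bar\partial\rho\le\omega'$ almost everywhere. Taking traces gives
$$|\nabla\rho|^2\le p+\Delta u. \tag{1}$$

By Bishop's comparison theorem, the $\omega'$-volume of $\{\rho\le R\}$ is at most $C_\varepsilon e^{c\sqrt\varepsilon R}$, where $c$ depends only on $p$. The same bound holds for the $\omega$-volume, with a different $C_\varepsilon$. Fix $\varepsilon$ with $c\sqrt\varepsilon<2\delta$. Since $u$ is bounded, the function
$$\psi=C\exp(2\delta^2u-\delta\rho)$$
is square integrable. Choose $C>0$ so that $\int\psi^2=1$.

Put $a=\int\psi^2|\nabla u|^2$ and $b=\int\psi^2|\nabla\rho|^2$. Both are finite. Multiply (1) by $\psi^2$ and integrate by parts. This is allowed because $M$ is complete, $\psi^2$ and $\nabla\psi^2$ are integrable, and $\nabla u$ and $\Delta u$ are bounded. We obtain
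$$b\le p-4\delta^2a+2\delta\sqrt{ab}\le p-2\delta^2a+\tfrac12b .$$
Thus $2\delta^2a+\frac12b\le p$, and
$$\int|\nabla\psi|^2\le8\delta^4a+2\delta^2b\le4p\delta^2 .$$
Take $\chi=\psi^2$ and apply Cauchy–Schwarz. ∎

## 3. The invariant measure

The map $\xi\mapsto\iota_\xi\omega$ extends to an algebra homomorphism $v\mapsto v^\flat$ from $\Lambda^\bullet T_X$ to $(0,\bullet)$-forms. Since $d\omega=0$, it sends holomorphic polyvector fields to $\bar\partial$-closed forms.

Let $L$ be a Hermitian flat line bundle and let $v\in H^0(X,\Lambda^pT_X\otimes L)$, with $p\ge1$. Call a non-empty compact set $K\subset X$ *regular for $v$* if:

* $v$ has no zero on $K$;
* each point of $K$ has a coordinate neighbourhood $B\times B'$, with $B\subset\mathbb C^p$ a ball, in which $K=B\times K'$ and $v|_K$ is a multiple of $\partial_1\wedge\dots\wedge\partial_p$.

The plaques $B\times\{y\}$, $y\in K'$, glue to immersed submanifolds, the leaves of $K$.

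**Proposition 5.** If $v$ has a regular compact set, then $[v^\flat]\neq0$ in $H^p(X,L)$.

*Proof.* Let $M$ be a leaf of $K$. Finitely many relatively compact subcharts cover $K$. Hence $(M,\omega|_M)$ is complete and of bounded geometry, and $f=-\log|v|^2$ lies in $C_b^\infty(M)$.

On a plaque, $v=h\,\partial_1\wedge\dots\wedge\partial_p$ in a flat unitary frame of $L$, with $h$ holomorphic and nowhere zero. So $|v|^2=|h|^2\det(g_{j\bar k})$, and $\operatorname{Ric}(\omega|_M)=i\partial\bar\partial f$.

Take $\chi_j$ from Proposition 4 with $\delta\to0$. For smooth $2p$-forms $\varphi$ on $X$, put $T_j(\varphi)=\int_M\chi_j\varphi$. These currents have bounded mass, so a subsequence converges to a current $T$ with $T(\omega^p)=1$. The value $T(\varphi)$ depends only on $\varphi|_M$. Stokes' theorem on the complete manifold $M$ gives
$$|T_j(d\eta)|\le C\sup|\eta|\int_M|\nabla\chi_j|\longrightarrow0 ,$$
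so $T$ is closed.

Suppose $v^\flat=\bar\partial\gamma$. Choose a smooth $L^{-1}$-valued $(p,0)$-form $\theta$ on $X$ with $\theta(v)=1$ on $K$. Then $\theta|_M$ is holomorphic and of top holomorphic degree. Therefore
$$d(\theta\wedge\gamma)|_M=\pm\,(\theta\wedge v^\flat)|_M=c\,\omega^p|_M$$
for a constant $c\ne0$. Applying $T$ gives $0=c$, a contradiction. ∎

When $M$ is a symplectic leaf and $v=\pi^{p/2}$, the form $\theta|_M$ is a constant multiple of the Liouville form. A limit of the measures $\chi_j|\theta|^2$ is then invariant under all local Hamiltonian vector fields, by the same integration by parts. This is the invariant measure described in the introduction, and $T$ is its associated current.

## 4. Complementary foliations

**Proposition 6.** Suppose $T_X=F\oplus G$, where $F$ and $G$ are foliations. Let $M$ and $N$ be the universal covers of their leaves through a point. Then there is a holomorphic covering $M\times N\to X$ sending $T_M$ to $F$ and $T_N$ to $G$.

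We may assume that both ranks are positive. The manifold $X$ is covered by *product charts* $(x,y)\in B\times B'$, where $B,B'$ are balls, $F=\ker dy$ and $G=\ker dx$.

Call a holomorphic map $f(z,w)$ to $X$ *split* if its $z$-derivatives lie in $F$ and its $w$-derivatives lie in $G$. Locally, in a product chart, this means $f=(x(z),y(w))$. A split germ is determined by its restrictions to the two axes through its base point.

We use two standard facts about holomorphic discs in $X$ [MS, Chapter 4].

1. There is $\hbar>0$ such that a disc of area less than $\hbar$ maps the concentric disc of half the radius into a product chart.
2. A sequence of discs of bounded area has a subsequence converging locally uniformly off a finite set. The limit extends to a holomorphic disc of finite area.

In the next two lemmas $z,w\in\mathbb C$, and we write $z=t+n$, $w=t-n$. A split germ is also determined by its restriction to the line $n=\text{const}$ through its base point.

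**Lemma 7.** Let $g:\{|t|<\rho\}\to X$ be holomorphic of finite area. For some $\varepsilon>0$, it extends to a split map on the convex domain
$$|n|<d(t):=\min\bigl(\varepsilon,(\rho-|t|)/4\bigr).$$

*Proof.* By absolute continuity of the area integral, choose $\varepsilon$ so that $g$ has area less than $\hbar$ on every subdisc of radius at most $4\varepsilon$. Then $g$ maps the disc of radius $2d(t)$ about $t$ into a product chart. Write $g=(x,y)$ there and set
$$f(t,n)=\bigl(x(t+n),\,y(t-n)\bigr). \tag{2}$$
This is independent of the chart for small $n$. By the identity theorem it is independent of the chart for all $|n|<d(t)$. ∎

**Lemma 8.** Let $f$ be split on a domain $\Omega\subset\mathbb C^2$. Let $q$ be a smooth boundary point whose complex tangent line is parallel to neither axis. Then $f$ extends across $q$.

*Proof.* Translate and rescale $z$ and $w$ so that $q=0$ and the complex tangent line is $n=0$. Let $J$ be $+1$ on $F$ and $-1$ on $G$, and put $\kappa=\sup_X\|J\|\ge1$. A split map satisfies $\partial_nf=J\partial_tf$, so
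$$|\partial_nf|\le\kappa|\partial_tf| . \tag{3}$$

Choose $\vartheta$ so that the direction $n=-e^{i\vartheta}$ points into $\Omega$. For small $\delta>0$, put $n_s=(s-\delta)e^{i\vartheta}$. The disc $\{|t|\le R,\ n=n_0\}$ lies in $\Omega$ with $R=c\sqrt\delta$, for some $c>0$ independent of $\delta$. Fix $\delta$ so small that $R>4\kappa\delta$. Consider the convex sets
$$\Gamma_\tau=\{(t,n_s):0\le s<\tau,\ |t|<R-4\kappa s\}.$$

Let $\tau$ be the supremum of the values for which the germs of $f$ on the initial disc continue analytically along $\Gamma_\tau$. Then $\tau>0$, and the continuation exists along $\Gamma_\tau$ itself. It suffices to show that $\tau>\delta$, because the continuation then reaches $q$ along a segment in $\Omega$. Suppose $\tau\le\delta$.

Write $f_s=f(\cdot,n_s)$ and $f_s^*\omega=e\,dA$. For $R'<R$ and $\rho(s)=R'-4\kappa s>0$, the identity $d\omega=0$ and (3) give
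$$\frac d{ds}\int_{|t|<\rho(s)}f_s^*\omega=\int_{|t|=\rho(s)}\iota_{\partial_s}f^*\omega-4\kappa\int_{|t|=\rho(s)}e\,d\ell\ \le\ 0 .$$
Letting $R'\to R$, we see that the areas of the discs $f_s$ are bounded.

Put $\rho=R-4\kappa\tau>0$. By fact 2, there are $s_j\uparrow\tau$ such that $f_{s_j}$ converges off a finite set to a disc $g$ of finite area on $\{|t|<\rho\}$. Place $g$ on the line $n=n_\tau$, and let $\tilde f$ be its extension from Lemma 7.

Take $t_0$ outside the finite set. For large $j$, the maps $f_{s_j}$ send a fixed disc about $t_0$ into one product chart. So, for large $j$, formula (2) extends the germ of $f$ at $(t_0,n_{s_j})$ to a bidisc containing $(t_0,n_\tau)$. This extension agrees with $f$ on the intersection of the bidisc with $\Gamma_\tau$, which is convex. It therefore restricts to $g$ on $n=n_\tau$, and equals $\tilde f$ near $(t_0,n_\tau)$.

Hence $f$ and $\tilde f$ agree on the convex intersection of their domains. Since $\kappa\ge1$, the domain of $\tilde f$ contains $\Gamma_{\tau+\varepsilon}\setminus\Gamma_\tau$. This contradicts the choice of $\tau$. ∎

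**Lemma 9.** Let $M,N$ be any connected, simply connected complex manifolds. Let $u:M\to X$ and $v:N\to X$ be holomorphic, tangent to $F$ and $G$ respectively, with $u(m_0)=v(n_0)$. Then there is a unique split map $f:M\times N\to X$ with $f(\cdot,n_0)=u$ and $f(m_0,\cdot)=v$.

*Proof.* A product chart gives a unique split germ at $(m_0,n_0)$. We must continue it.

*Balls.* Suppose first that $M,N$ are unit balls. Using automorphisms and exhaustion, we may assume that the base points are the centres and that $u,v$ are defined near the closed balls.

The germ continues along $\overline M\times\{0\}$. At $(z_0,0)$ it is $\bigl(x(u(z)),y(h(v(w)))\bigr)$, where $h$ is the holonomy of $F$ along $u([0,z_0])$. It continues likewise along $\{0\}\times\overline N$. So $f$ is defined near the union of these two sets, and hence on
$$\Omega_k=\{\|z\|^k+\|w\|^k<1\}$$
for small $k>0$.

Suppose $f$ is defined on $\Omega_k$. We claim that it extends across each $q=(z_0,w_0)\in\partial\Omega_k$. This is already known if $z_0=0$ or $w_0=0$. Otherwise, Lemma 8 applies in the plane $\mathbb Cz_0\times\mathbb Cw_0$. Thus $f$ maps the points of $\Omega_k$ in that plane near $q$ into one product chart. For $(z_1,w_1)=(1-\delta)q$ with $\delta>0$ small, the formula
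$$(z,w)\mapsto\bigl(x(f(z,w_1)),\ y(f(z_1,w))\bigr)$$
defines a split map near $[z_1,z_0]\times[w_1,w_0]$. It agrees with $f$ near $(z_1,w_1)$, hence along the segment towards $q$. This proves the claim.

So $f$ extends to a neighbourhood of the compact star-shaped set $\overline{\Omega_k}$, and hence to $\Omega_{k'}$ for some $k'>k$. Since also $\Omega_k=\bigcup_{l<k}\Omega_l$, it extends to every $\Omega_k$. Their union is $M\times N$.

*General case.* Given a path in $M\times N$ starting at $(m_0,n_0)$, subdivide it at points $(m_i,n_i)$ so that the $i$-th piece lies in a product of coordinate balls $B_i\times B_i'$. Use the case of balls to construct split maps $f_{ij}$ on $B_i\times B_j'$ inductively. The axes through $(m_{i-1},n_{j-1})$ are $f_{i,j-1}(\cdot,n_{j-1})$ and $f_{i-1,j}(m_{i-1},\cdot)$, replaced by $u$ when $j=1$ and by $v$ when $i=1$.

By uniqueness and the identity theorem, adjacent maps agree near their common grid points. So the $f_{ii}$ continue the germ along the path. The monodromy theorem finishes the proof. ∎

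*Proof of Proposition 6.* Lemma 9, applied to the universal covers of the two leaves, gives a split map $\Phi:M\times N\to X$. Let $P=B\times B'$ be a product chart, and suppose $\Phi(m,n)=(b,b')\in P$.

Apply Lemma 9 to the inclusion of $B\times\{b'\}$ and to $\Phi(m,\cdot)$. We get a split map $\Psi:B\times N\to X$. The map $\Psi(\cdot,n_0)$ takes values in the original leaf of $F$, so it lifts to $\alpha:B\to M$ with $\alpha(b)=m$. By uniqueness, $\Psi=\Phi\circ(\alpha\times\mathrm{id})$. In particular $\Phi(\alpha(x),n)=(x,b')$.

Symmetrically, there is $\beta:B'\to N$ with $\beta(b')=n$ and $\Phi(m,\beta(y))=(b,y)$. Uniqueness again gives $\Phi\circ(\alpha\times\beta)=\mathrm{id}_P$.

Thus every point of $\Phi^{-1}(P)$ lies on a holomorphic section over $P$. The dimensions are equal, so $\Phi$ is a local biholomorphism and $P$ is evenly covered. As $X$ is connected, $\Phi$ is a covering. ∎

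## 5. Proofs of Theorems 1 and 2

**Theorem 1(b) and (c).** The closure of a leaf is a union of leaves. Let $2s$ be the minimal rank of $\pi$ on this closure, and let $K$ be the compact subset where that rank is attained. Then $s\ge r$, and we must show that $s=r$. We may assume $s>0$.

In a Weinstein chart at a point of $K$, the structure $\pi$ is the product of a symplectic structure of dimension $2s$ and a transverse Poisson structure. The transverse structure vanishes at all points of $K$ in the chart. So $K$ is regular for $v=\pi^s$, and Proposition 5 gives
$$[\pi^\flat]^s\ne0\quad\text{in }H^{2s}(X,\mathcal O_X). \tag{4}$$

The harmonic representative of $[\pi^\flat]$ is $\bar\tau$ for a holomorphic 2-form $\tau$. Then $\bar\tau^s$ is the harmonic representative of (4). Hence
$$0<\|\bar\tau^s\|^2=\bigl((\pi^s)^\flat,\bar\tau^s\bigr)_{L^2}=c\int_X\tau^s(\pi^s)\,\omega^{\dim X}$$
for a constant $c$. The holomorphic function $\tau^s(\pi^s)$ is therefore a nonzero constant.

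So $\pi^s$ vanishes nowhere on $X$, and $s=r$. This proves (c). Part (b) follows from (4) and Hodge symmetry.

**Theorem 1(a).** We may assume $r>0$. View $\pi$ and $\tau$ as maps $T_X^*\to T_X$ and $T_X\to T_X^*$, and put $A=\pi\tau$. The characteristic polynomial of $A$ has holomorphic, hence constant, coefficients.

At a point where $\pi$ has rank $2r$, the condition $\tau^r(\pi^r)\ne0$ says that $\tau$ is nondegenerate on $\operatorname{im}\pi$. So $A$ has exactly $2r$ nonzero eigenvalues, counted with multiplicity, there and hence everywhere. We obtain a holomorphic decomposition $T_X=F\oplus G$, where $F$ has rank $2r$, and $A$ is invertible on $F$ and nilpotent on $G$.

The projection onto $F$ is a polynomial in $A$, and $A\pi=\pi A^*$. Therefore $\pi=\pi_F+\pi_G$, with $\pi_F\in\Lambda^2F$ and $\pi_G\in\Lambda^2G$. Since $F\subset\operatorname{im}\pi$, the bivector $\pi_F$ is nondegenerate on $F$.

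Let $\sigma$ be the holomorphic 2-form that has kernel $G$ and is inverse to $\pi_F$ on $F$. It is closed because $X$ is compact Kähler. So $G$ is integrable, and $\sigma$ descends to a symplectic form on each local leaf space of $G$.

Let $x_1,\dots,x_{2r}$ be Darboux coordinates on such a leaf space. Their $\pi$-brackets are constant, so their Hamiltonian vector fields commute. These fields span $F$, so $F$ is integrable. Complete $x$ by first integrals $y$ of $F$. In the coordinates $(x,y)$, these Hamiltonian fields are the $\pm\partial/\partial x_i$, and they preserve $\pi$. Thus
$$\pi=\pi_F(x)+\pi_G(y).$$

Pull $\pi$ back by the covering of Proposition 6. The result is the product of a symplectic structure on $M$ and a Poisson structure on $N$. The latter vanishes over the points where $\pi$ has rank $2r$. ∎

**Theorem 2.** The bundle $L=\det F^*$ is Hermitian flat, and $X$ is regular for the section $v\in H^0(X,\Lambda^pT_X\otimes L)$ defining $F$. By Proposition 5, $[\iota_v\omega^p]\ne0$ in $H^p(X,L)$. It is proved in [DPPT2, §3.4] that a foliation with $c_1=0$ and with this class nonzero has a complementary foliation and torsion determinant. Now apply Proposition 6. ∎

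## 6. Proof of Theorem 3

A Fano manifold has $h^{2,0}=0$, so the first assertion follows from Theorem 1(b) and (c).

Now let $\dim X=6$. By the main theorem of [GP], Bondal's bounds hold for $D_4$ and $D_2$. Suppose, for a contradiction, that $D_0$ is finite.

### Step 1: a minimal invariant subvariety

Let $Z$ be the modular vector field of a local holomorphic volume form. It preserves $\pi$, and it changes by a Hamiltonian vector field when the volume form changes.

Call a subvariety *invariant* if all local Poisson vector fields preserve it. Examples are the $D_{2k}$, and the components, intersections and singular loci of invariant subvarieties. A finite invariant set lies in $D_0$, and $Z$ vanishes on it.

Let $Y$ be an irreducible invariant subvariety of minimal positive dimension $d$. Then $U=Y\setminus D_0$ is smooth, and $\pi$ has constant rank $2k>0$ on $U$. Let $F$ be the symplectic foliation of $U$.

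The section $(Z\wedge\pi^k)|_Y$ does not depend on the volume form, so its zero set is invariant. If it vanished identically, then $\operatorname{Sing}Y\cup(D_{2k-2}\cap Y)$ would have dimension at least $2k-1$ by [GP, Lemma 16] (restated in [DPPT3, §4.3]). But that set is finite. By minimality of $Y$, the field $Z$ is therefore nowhere tangent to $F$ on $U$.

By the first assertion of the theorem, $Y$ contains a point $x\in D_0$. There $Z(x)=0$.

### Step 2: a dimension count

In a chart about $x$, let $C\subset Y\times\mathbb C^6$ be the closure of the total space of $F$. It has pure dimension $d+2k$. The map
$$C\to\mathbb C^6,\qquad(y,\xi)\mapsto\xi-Z(y),$$
has an isolated zero at $(x,0)$. Hence $d+2k\le6$. Since $d\ge2k+1$, we get $k=1$ and $d\in\{3,4\}$.

### Step 3: the resolution

Replace $Y$ by a small contractible Stein neighbourhood of a point over $x$ in its normalisation, and $U$ by the punctured neighbourhood. Blow up the point and take a functorial log resolution $\tilde Y$. Its exceptional divisor is $E=\bigcup E_i$, with $\tilde Y\setminus E=U$.

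The field $Z$ lifts to $\tilde Y$ and is tangent to each $E_i$. It also acts on a relatively ample bundle $\mathcal O(-\sum m_iE_i)$. By Borel's fixed point theorem it has a zero on each $E_i$. So it suffices to construct a smooth 1-form on $\tilde Y$ whose value on $Z$ is $1$.

We use the following facts about isolated singularities. For (i)–(iii) see [St] and [FL, §1]; for (iv) see [SS].

(i) $H^j_E(\tilde Y,\Omega^i(\log E))=0$ for $i+j<d$.

(ii) The complex $Q^\bullet=\Omega^\bullet(\log E)/\Omega^\bullet$ computes $H_E^{\bullet+1}(\tilde Y,\mathbb C)$, and its Hodge spectral sequence degenerates at $E_1$.

(iii) $H^m(\tilde Y,\mathbb C)\to H^m(U,\mathbb C)$ is surjective for $m<d$.

(iv) For $d\ge3$, holomorphic 1-forms on $U$ extend to $\tilde Y$.

Since $Z$ preserves $F$ and is nowhere tangent to it, there are local holomorphic functions $t_\alpha$ on $U$, constant along $F$, with $Z(t_\alpha)=1$. The differences $dt_\alpha-dt_\beta$ lie in the annihilator of $F\oplus\mathcal OZ$, which has rank $d-3$.

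If $d=3$, the forms $dt_\alpha$ glue, and (iv) gives the contradiction. This is the argument of [SS].

### Step 4: the case $d=4$

The differences now lie in a line bundle. So $(dt_\alpha\wedge dt_\beta)$ is a Čech cocycle of closed 2-forms, and defines a class in $\mathbb H^3(U,\Omega^{\ge2})$.

Put $\theta=\sum\rho_\alpha dt_\alpha$ for a partition of unity $\rho_\alpha$. Then $\theta(Z)=1$. The image of our class in $H^1(U,\Omega^2)$ is represented, up to sign, by
$$\eta=\theta\wedge\bar\partial\theta=\bar\partial(\theta\wedge dt_\alpha),$$
and $\iota_Z\eta=\bar\partial\theta$.

*The class extends to $\tilde Y$.* The logarithmic de Rham complex has no hypercohomology with supports in $E$. Hence, by (i),
$$\mathbb H^4_E\bigl(\Omega^{\ge2}(\log E)\bigr)=\mathbb H^3_E\bigl(\Omega^{\le1}(\log E)\bigr)=0 .$$
So the class extends to $\mathbb H^3(\tilde Y,\Omega^{\ge2}(\log E))$. Its image in $H^4_E(\tilde Y,\mathbb C)$ vanishes by (iii). Its image in $\mathbb H^3(Q^{\ge2})$ then vanishes by (ii). It therefore comes from $\mathbb H^3(\tilde Y,\Omega^{\ge2})$.

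Consequently there is a smooth $\bar\partial$-closed $(2,1)$-form $\tilde\eta$ on $\tilde Y$ with $\tilde\eta=\eta+\bar\partial b$ on $U$, for a smooth $(2,0)$-form $b$. The form $\theta'=\theta-\iota_Zb$ satisfies
$$\theta'(Z)=1,\qquad\bar\partial\theta'=\iota_Z\tilde\eta\quad\text{on }U.$$

*The form $\iota_Z\tilde\eta$ is $\bar\partial$-exact on $\tilde Y$.* Its class in $H^1(\tilde Y,\Omega^1)$ vanishes on $U$. By (i) it vanishes in $H^1(\tilde Y,\Omega^1(\log E))$. By the residue sequence it equals $\sum a_i[E_i]$ for some $a_i\in\mathbb C$.

On a compact Kähler manifold, contraction with a holomorphic vector field that has a zero induces the zero map on Hodge cohomology [CL]. So $\sum a_i[E_i]$ restricts to zero on every $E_j$. The negativity lemma, applied to real and imaginary parts, gives $a_i=0$ for all $i$.

Write $\iota_Z\tilde\eta=\bar\partial\lambda$ with $\lambda$ a smooth $(1,0)$-form on $\tilde Y$. Then $\theta'-\lambda$ is holomorphic on $U$, so it extends by (iv). Thus $\theta'$ is smooth on $\tilde Y$, and $\theta'(Z)=1$ everywhere. This is impossible at a zero of $Z$. Hence $D_0$ contains a curve. ∎
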